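\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
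\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\hS}{\widehat S}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\DF}{\mathrm{DF}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Locally analytic $\Ext^1$ for $\GL_n(L)$ in the supercuspidal case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For supercuspidal representations of $\GL_n(L)$, with $n$ and the $p$-adic field $L$ arbitrary, we construct the $\Ext^1$-isomorphisms predicted by Breuil at the two extreme simple roots, and relate them to completed cohomology. The remaining steps of the Hodge filtration are detected by higher $\Ext$ groups, which we compute in all degrees.
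\end{abstract}

\section{Introduction}\label{secInt}

Let $L$ be a finite extension of $\Q_p$, let $n\geq 2$ and $G=\GL_n(L)$, and let $E$ be a sufficiently large finite extension of $\Q_p$. To an $n$-dimensional de Rham representation $r$ of $\Gal_L$ over $E$ with regular Hodge--Tate weights one attaches:
\begin{itemize}
\item the Deligne--Fontaine module $\DF$ underlying $D_{\mathrm{pst}}(r)$, and its Weil--Deligne representation $\WD$;
\item the smooth representation $\pi$ of $G$ with $\rec(\pi\otimes|\det|^{\frac{1-n}{2}})\cong\WD$, where $\rec$ is as in \cite{HT};
\item an irreducible algebraic representation $W$ of $\mathrm{Res}_{L/\Q_p}\GL_n$, which records the Hodge--Tate weights.
\end{itemize}
Put $\pi_{\alg}=\pi\otimes_E W$. We assume throughout that $\WD$ is absolutely irreducible, that is, $\pi$ is supercuspidal. For $\GL_2(\Q_p)$ this is the de Rham non-trianguline case.

Fix $\sigma:L\hookrightarrow E$. The $\sigma$-component $D_\sigma$ of $D_{\dR}(r)$ is an $n$-dimensional $E$-vector space which depends only on $\DF$. By Schur's lemma it is attached to $\pi$ canonically up to a scalar. The Hodge filtration is a complete flag
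\[
\Fil_1(r)\subset\cdots\subset\Fil_n(r)=D_\sigma,\qquad \dim_E\Fil_j(r)=j .
\]
These flags, for varying $\sigma$, are what $\pi_{\alg}$ fails to see. Breuil predicts where they appear on the automorphic side (\cite{Br}; we follow the formulation of \cite[\S~1]{BD}, given there for $L=\Q_p$).

\begin{conjecture}\label{conj}
For $1\leq j\leq n-1$ there are an admissible locally analytic representation $\pi^{(j)}$ of finite length and an isomorphism
\[
\Ext^1_G(\pi^{(j)},\pi_{\alg})\xrightarrow{\ \sim\ }\wedge^jD_\sigma ,
\]
both depending only on $\pi_{\alg}$ and $\sigma$, with the following property. If $r$ comes from an automorphic form on a definite unitary group, then every embedding of $\pi_{\alg}$ in the corresponding Hecke eigenspace of completed cohomology extends to an embedding of the extension given by the line $\wedge^j\Fil_j(r)$.
\end{conjecture}

For supercuspidal $\pi$, Ding \cite{Ding} established the isomorphism for $\GL_2(\Q_p)$, using $(\varphi,\Gamma)$-modules and the $p$-adic local Langlands correspondence. Su \cite{Su} treated $\GL_2(L)$ by wall-crossing on the Drinfeld curves, and Qiu and Su \cite{QS} proved a global counterpart for unitary Shimura curves. More recently Li, Su and Wu \cite{LSW} obtained duality and finiteness theorems for the coherent cohomology of Drinfeld spaces of any dimension. For $n\geq3$, the cases of the conjecture that we know of concern principal series or Steinberg representations (see \cite{Br,BD}).

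In this note $n$, $L$ and the weights are arbitrary. From the Drinfeld tower of dimension $n-1$ we build locally analytic representations $\pi_{c,1},\dots,\pi_{c,n-1}$, and prove
\[
\Ext^j_G(\pi_{c,j},\pi_{\alg})\cong D_\sigma\qquad(1\leq j\leq n-1).
\]
We also determine the $\Ext$ groups in all other degrees (Theorem \ref{thmloc}). We then show that the classes which become trivial in completed cohomology are exactly those of $\Fil_j(r)$ (Theorem \ref{thmglob}). The case $j=1$ and its dual give the isomorphism of Conjecture \ref{conj}, with local-global compatibility, for $j=1$ and $j=n-1$. For $\GL_3(L)$ these are all the values of $j$. No Taylor--Wiles hypothesis is needed.

\begin{remark}\label{remshort}
This falls short of Conjecture \ref{conj} in the following ways. We do not prove that $\pi_{c,1}$ is admissible or of finite length. We extend embeddings of $\pi_{\alg}$ to morphisms, and these are shown to be injective only if $\pi_{c,1}$ is topologically irreducible. Unconditionally some embedding extends; for all of them we use multiplicity one. Finally, for $2\leq j\leq n-2$ we recover $\Fil_j(r)$ from an $\Ext^j$, and do not construct $\pi^{(j)}$.
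\end{remark}

The local argument computes the Lie algebra cohomology of the truncated de Rham complex of the tower. The global argument uses $p$-adic uniformization, as Dospinescu and Le Bras \cite{DLB} did for $\GL_2(\Q_p)$. Reading a Hodge filtration from morphisms to the de Rham complex in a derived category is an idea of Schraen \cite{Schr} in the Steinberg case; see also \cite{BQ}.

\section{Main results}\label{secMain}

Put $d=n-1$ and $P_m(t)=\prod_{i=1}^m(1+t^{2i-1})$. Let $C=\mathbb C_p\supset E$, viewed through $\sigma$ as a completed algebraic closure of $L$. Then $D_\sigma\otimes_EC$ is the representation $\WD\otimes_E C$ of the Weil group $W_L$. Let $\fg=\mathrm{Lie}(G)\otimes_{\Q_p}E$, and let $D(G)$ be the algebra of $E$-valued locally $\Q_p$-analytic distributions. We write $(-)^\vee$ for the strong dual and $\tilde\pi$ for the smooth contragredient. As in \cite{Br}, for locally analytic representations we set
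\[
\Ext^i_G(\pi_1,\pi_2)=\Ext^i_{D(G)}(\pi_2^\vee,\pi_1^\vee),
\]
computed among abstract modules, without fixing a central character. If $N^\bullet$ is a complex, $N^{<k}$ is its quotient formed by the terms of degree $<k$.

Let $B$ be the central division algebra over $L$ of invariant $1/n$, and let $\rho$ be the Jacquet--Langlands transfer of $\pi$ to $B^\times$. Fix a compact open normal subgroup $K_B\subset B^\times$ acting trivially on $\rho$, and let $M$ be the Drinfeld space of level $K_B$ over $C$ (\cite{RZ}). It is a disjoint union of smooth Stein spaces of dimension $d$, indexed by the height in $\Z$. It has an action of $G\times B^\times$, a Weil descent datum, and an \'etale $G$-equivariant period map to $\bP^d$. We normalize the actions as in \cite{Dat}. For $\ell\neq p$, non-abelian Lubin--Tate theory (\cite{Har,HT,Dat}) then gives
\begin{equation}\label{ladic}
\Hom_G\big(H^d_c(M,\overline\Q_\ell(d)),\pi\big)\cong\rho\otimes\WD .
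\end{equation}

Suppose that a uniformizer $\varpi\in G$ acts trivially on $\pi$. The space $M/\varpi^\Z$ descends to $L$. Let $Y$ be its base change to $E$, and put
\[
\Omega^\bullet_\pi=\Hom_{B^\times}(\rho,\Omega^\bullet(Y)).
\]
In general we write $\pi=\pi_0\otimes\eta\circ\det$, with $\pi_0$ of this kind and $\eta$ unramified, and put $\Omega_\pi^\bullet=\Omega^\bullet_{\pi_0}\otimes\eta^{-1}\circ\det$. In all cases $\Omega^\bullet_\pi\widehat\otimes_EC\cong\Hom_{B^\times}(\rho,\Omega^\bullet(M))$. The terms of $\Omega_\pi^\bullet$ are duals of locally analytic representations (\cite[\S~3]{DLB}, \cite{LSW}), and the differentials have closed image (\cite{GK3}).

Let $\chi$ be the infinitesimal character of $W^\vee$, and let $(-)_\chi$ denote the generalized eigenspace for the centre $Z(\fg)$ of $U(\fg)$. The dual BGG complex is
\[
N^\bullet=(W^\vee\otimes_E\Omega_\pi^\bullet)_\chi,\qquad\text{so that}\quad H^a(N^\bullet)=W^\vee\otimes_EH^a(\Omega^\bullet_\pi).
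\]
For $1\leq j\leq d$ we define
\[
Z_j=\mathrm{Im}\big(N^{n-j-1}\to N^{n-j}\big),\qquad \pi_{c,j}=Z_j^\vee,\qquad X=\Hom_{D(G)}\big(\pi_{\alg}^\vee,H^d(N^\bullet)\big).
\]
Hyodo--Kato theory gives a linear action of $W_L$ on $X_C=X\otimes_EC$, recalled in \S~\ref{secProofs}. We need the following auxiliary fact.

\begin{proposition}\label{propX}
We have $\RHom_{D(G)}(\pi_{\alg}^\vee,H^a(N^\bullet))=0$ for $a\neq d$. There is an $E$-linear isomorphism $X\cong D_\sigma$, unique up to a scalar, which is $W_L$-equivariant after extending scalars to $C$.
\end{proposition}

For $n=2$ this is contained in \cite{CDN}. For related results in higher dimension see \cite{Jun,DN}. The proof below follows the global method of \cite{Har} and \cite{CDN}.

From now on we identify $X$ with $D_\sigma$. By the proposition, $x\in X$ lifts uniquely to a morphism $\pi_{\alg}^\vee[-d]\to N^\bullet$ in the derived category. Composing with $N^\bullet\to N^{<k}\to Z_j[1-k]$, where $k=n-j$, we get a class
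\[
c_j(x)\in\Ext^j_G(\pi_{c,j},\pi_{\alg}).
\]
For $j=1$ and $x\neq0$ this is, up to sign, the class of an extension of locally analytic representations
\[
0\to\pi_{\alg}\to\cE_x\to\pi_{c,1}\to0,
\]
where $\cE_x^\vee$ is the preimage of $x(\pi_{\alg}^\vee)$ under $N^d\to H^d(N^\bullet)$.

\begin{theorem}\label{thmloc}
Let $1\leq j\leq n-1$.
\begin{enumerate}
\item[(i)] The map $c_j:D_\sigma\to\Ext^j_G(\pi_{c,j},\pi_{\alg})$ is bijective. In particular $\Ext^1_G(\pi_{c,1},\pi_{\alg})$ has dimension $n$, and each of its non-zero classes is represented by some $\cE_x$.
\item[(ii)] We have
\[
\sum_i\dim_E\Ext^i_G(\pi_{c,j},\pi_{\alg})\,t^i=n\,t^j(1+t)\big(1+t^{2(n-j)-1}\big)P_{n-1}(t)\,P_n(t)^{[L:\Q_p]-1}.
\]
\item[(iii)] If $\pi'$ is supercuspidal, $W'$ is irreducible algebraic and $\pi'\otimes W'\not\cong\pi_{\alg}$, then $\Ext^i_G(\pi_{c,j},\pi'\otimes W')=0$ for all $i$.
\end{enumerate}
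\end{theorem}

\begin{remark}
For $n=2$, part (i) is the result of \cite{Su}, stated there in the locally $\sigma$-analytic category. For $\GL_2(\Q_p)$ and trivial $W$, the representation $\pi_{c,1}$ is, up to normalization, the representation $\pi_c$ of \cite{Ding}, by \cite{DLB}. In that case (ii) gives the dimensions $2,6,6,2$ in degrees $1,2,3,4$, and $0$ elsewhere.
\end{remark}

We turn to the global statement. Let $F=F^+F_0$, where $F^+$ is totally real and $F_0$ is an imaginary quadratic field in which $p$ splits. Let $H/F^+$ be the unitary group of a totally definite hermitian space of dimension $n$ over $F$. Let $v\mid p$ be a place of $F$ with $F_v=L$. We also write $v$ for the place of $F^+$ below it, so that $H(F_v^+)=G$. Fix a compact open subgroup $K^v\subset H(\A_{F^+}^{\infty,v})$ and put $\cY=H(\A_{F^+}^{\infty,v})/K^v$. Fix also an irreducible algebraic representation $V$ over $E$ of the product of the groups $H(F^+_w)$ for $w\mid p$, $w\neq v$. Completed cohomology is the admissible Banach representation of $G$
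\[
\hS=\{\phi:G\times\cY\to V\text{ continuous}\ \mid\ \phi(\gamma g,\gamma y)=\gamma\phi(g,y)\text{ for }\gamma\in H(F^+)\}.
\]
Let $\bT$ be the $E$-algebra of spherical Hecke operators at the places above the primes split in $F_0$, omitting a finite set of primes which contains $p$ and the primes of bad level. Let $\fm\subset\bT$ be a maximal ideal with residue field $E$ such that
\[
T=\Hom_G(\pi_{\alg},\hS[\fm])\neq0 .
\]
By base change (\cite{Shin}) and \cite{Car}, there is an $n$-dimensional representation $r_\fm$ of $\Gal_F$ attached to $\fm$. Its restriction $r$ to $\Gal_L$ is de Rham, and gives back $\pi$ and $W$ as in \S~\ref{secInt}.

We say that \emph{multiplicity one holds} if each automorphic representation of $H$ contributing to $T$ occurs with multiplicity one. This is predicted by the endoscopic classification, and is known under the hypotheses of \cite[\S~5]{Lab}.

\begin{theorem}\label{thmglob}
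Let $0\neq x\in D_\sigma$.
\begin{enumerate}
\item[(i)] Restriction $\Hom_G(\cE_x,\hS[\fm]^{\an})\to T$ is injective. Its source is non-zero if and only if $x\in\Fil_1(r)$. If $x\in\Fil_1(r)$ and multiplicity one holds, it is bijective.
\item[(ii)] For $1\leq j\leq n-1$, we have $x\in\Fil_j(r)$ if and only if there is a non-zero $f\in T$ such that $f_*c_j(x)=0$ in $\Ext^j_G(\pi_{c,j},\hS^{\an})$. If $x\in\Fil_j(r)$ and multiplicity one holds, every $f\in T$ has this property.
\item[(iii)] For all sufficiently large $a$, part (ii) remains true with $\hS$ replaced by $\hS[\fm^a]$.
\end{enumerate}
\end{theorem}

Let $\theta(g)={}^tg^{-1}$. Let $\pi^*_{c,1}$ be the twist by $\theta$ of the representation $\pi_{c,1}$ attached to $\tilde\pi\otimes W^\vee$.

\begin{corollary}\label{cordual}
There is an isomorphism $\Ext^1_G(\pi^*_{c,1},\pi_{\alg})\cong\wedge^{n-1}D_\sigma$, canonical up to a scalar. Theorem \ref{thmglob} (i) holds for these extensions, with $\wedge^{n-1}\Fil_{n-1}(r)$ in place of $\Fil_1(r)$.
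\end{corollary}

In particular, for $n=3$ the extensions which map non-trivially to $\hS[\fm]^{\an}$, for varying $\sigma$, determine the whole Hodge filtration, and hence $r$.

\section{Proofs}\label{secProofs}

The notation is that of \S~\ref{secMain}. Three local lemmas come first. We then recall $p$-adic uniformization, and prove the statements in order.

Let $\fh=\gl_n(E)$ be the $\sigma$-factor of $\fg$. The other factors act trivially on $\Omega^\bullet(Y)$. Let $\fp\subset\fh$ be the stabilizer of a point of $\bP^d$, and let $\fl\cong\gl_1\times\gl_{n-1}$ be a Levi factor. For $1\leq k\leq n$, let $\Sigma_k^\bullet$ be the cohomology of the quotient $\wedge^\bullet\fh^\vee/(\fp^\perp)^k$ of the Chevalley--Eilenberg complex, where $(\fp^\perp)$ is the ideal generated by $(\fh/\fp)^\vee$. This quotient is stable under contraction with elements of $\fp$. By Cartan's formula, $\fp$ therefore acts trivially on $\Sigma_k^\bullet$.

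\begin{lemma}\label{keyL}
(i) We have $\sum_b\dim\Sigma_k^b\,t^b=(1+t^{2k-1})P_{n-1}(t)$.

(ii) There is a spectral sequence of $D(G)$-modules, compatible with the projections as $k$ varies,
\[
E_2^{a,b}=H^a(\Omega_\pi^\bullet)\otimes_E\Sigma_k^b\ \Longrightarrow\ H^{a+b}(\fh,\Omega_\pi^{<k}),
\]
where $G$ acts trivially on $\Sigma^b_k$.
\end{lemma}

\begin{proof}
(i) The algebra $\fl$ acts semisimply on the complex and trivially on its cohomology, so we may pass to $\fl$-invariants. A cochain invariant under the centre of $\fl$ has the same degree in the duals of the two opposite nilradicals. On invariants, $(\fp^\perp)^k$ is therefore step $2k$ of the Hochschild--Serre filtration of $(\fh,\fl)$. The spectral sequence of that filtration has $E_1=E_2=E[c]/c^n\otimes H^\bullet(\fl)$, with $c$ in degree $2$. So the quotient has a multiplicative spectral sequence with $E_2=E[c]/c^k\otimes H^\bullet(\fl)$.

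Write $H^\bullet(\fl)=\wedge(y)\otimes U$. Here $y\in H^1(\gl_1)$ satisfies $d_2y=c$, and $U\cong H^\bullet(\gl_{n-1})$ is generated by the restrictions of the primitive classes of $\fh$ of degrees $1,3,\dots,2n-3$. The elements of $U$ are permanent cycles. Thus $E_3$ is free over $U$ on $1$ and $yc^{k-1}$. Both are permanent cycles, the second because it lies in the last column. This proves (i).

(ii) It suffices to treat $\Omega^\bullet(Y)$, equivariantly for $B^\times$. Consider the sheaf $\cC=\wedge^\bullet\fh^\vee\otimes\Omega^\bullet_Y$ of differential graded algebras, whose differential $\delta$ is the sum of the Chevalley--Eilenberg and de Rham differentials. It is the exterior algebra over $\cO_Y$ on $(\fh^\vee\otimes\cO_Y)\oplus\Omega_Y^1$. Let $\alpha:\Omega^1_Y\to\fh^\vee\otimes\cO_Y$ be dual to the action of $\fh$ by vector fields. Since $Y$ is \'etale over the homogeneous space $\bP^d$, the map $\alpha$ is the inclusion of a subbundle. Its fibre at a point $z$ is $\fp_z^\perp$, where $\fp_z$ is the stabilizer of the image of $z$.

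We use the change of variables familiar from equivariant de Rham theory. Let $\kappa:\Omega_Y^\bullet\to\cC$ be the $\cO_Y$-algebra map with $\kappa(\omega)=\omega+\alpha(\omega)$ on $1$-forms. For a function $\phi$ we have $\kappa(d\phi)=\delta\phi$, so $\kappa$ commutes with the differentials. Let $I$ and $J$ be the ideals generated by $\Omega_Y^1$ and $\kappa(\Omega^1_Y)$. Both are stable under $\delta$, and $\cC/I^k$ computes $H^\bullet(\fh,\Omega^{<k})$.

The sum $\Omega^1_Y+\kappa(\Omega_Y^1)=\Omega^1_Y\oplus\alpha(\Omega^1_Y)$ is a subbundle of rank $2d$. Hence $I$ and $J$ are locally generated by disjoint parts of a basis of the generators, and
\[
\gr_J^a(\cC/I^k)\cong\Omega^a_Y\otimes_{\cO_Y}\cC/(J+I^k).
\]
The differential of $\cC/(J+I^k)$ is $\cO_Y$-linear. This complex is the pull-back of the homogeneous complex on $\bP^d$ with fibre $\wedge^\bullet\fh^\vee/(\fp^\perp)^k$. The parabolic subgroup is connected, so it acts trivially on $\Sigma_k^b$. The cohomology bundles are therefore equivariantly isomorphic to $\Sigma_k^b\otimes\cO$.

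As $Y$ is Stein, the $J$-adic filtration on global sections gives a spectral sequence with $E_1^{a,b}=\Omega^a(Y)\otimes\Sigma^b_k$. By the Leibniz rule, $d_1$ is the de Rham differential of a connection on $\Sigma_k^b\otimes\cO$. This connection is pulled back from $\bP^d$, hence is trivial because $H^0(\bP^d,\Omega^1)=0$. We obtain the stated $E_2$-term. The filtration consists of closed $G$-stable subspaces and $\delta$ is continuous, so everything is $D(G)$-linear.
\end{proof}

Let $D^\infty(G)=D(G)/D(G)\fg$ be the algebra of smooth distributions. For a compact open subgroup $K$, let $e_K\in D^\infty(G)$ be its idempotent. For a $D^\infty(G)$-module $A$ put
\[
A^{\sm}=\bigcup_Ke_KA,\qquad e_\pi(A)=\Hom_G(\tilde\pi,A^{\sm}).
\]
We call $A$ \emph{complete} if $A\to\varprojlim_Ke_KA$ is bijective. The full dual of a smooth representation is complete. The functor $A\mapsto\varprojlim e_KA$ is exact, so complete modules are stable under kernels, cokernels and extensions. Since $\tilde\pi$ is projective among smooth representations with its central character, $e_\pi$ is exact on modules with a given central character.

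\begin{lemma}\label{lemhom}
Let $A^\bullet$ be a bounded complex of $D(G)$-modules.

(i) If each $H^b(\fg,A^\bullet)$ is complete and has a central character, there are natural exact sequences
\[
0\to e_\pi H^{i-1}(\fg,A^\bullet)\to\Ext^i_{D(G)}(\pi^\vee,A^\bullet)\to e_\pi H^i(\fg,A^\bullet)\to0 .
\]

(ii) If the terms of $A^\bullet$ have trivial infinitesimal character, then naturally
\[
\RHom_{D(G)}\big(\pi^\vee_{\alg},(W^\vee\otimes A^\bullet)_\chi\big)\cong\RHom_{D(G)}(\pi^\vee,A^\bullet).
\]
\end{lemma}

\begin{proof}
(i) The complex $D(G)\otimes\wedge^\bullet\fg$ is a free resolution of $D^\infty(G)$ (\cite[\S~3]{ST05}). This gives a spectral sequence
\[
\Ext^a_{D^\infty(G)}\big(\pi^\vee,H^b(\fg,A^\bullet)\big)\Longrightarrow\Ext^{a+b}_{D(G)}(\pi^\vee,A^\bullet).
\]
The exact functor $(-)^{\sm}$ to smooth representations has the exact right adjoint $Q\mapsto\varprojlim e_KQ$. For complete $A$, the group $\Ext^a_{D^\infty(G)}(\pi^\vee,A)$ is therefore the smooth $\Ext^a$ of $\tilde\pi$ with $A^{\sm}$. If $A$ has a central character, projectivity of $\tilde\pi$ modulo the centre shows that this group is $e_\pi(A)$ for $a=0,1$ and zero otherwise. The spectral sequence thus has two columns.

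(ii) The algebra $Z(\fg)$ is central in $D(G)$, so modules with different generalized infinitesimal characters are orthogonal. Tensoring with $W$ and with $W^\vee$ are exact adjoint functors on $D(G)$-modules (\cite{JLS}). The left side is therefore $\RHom_{D(G)}(\End(W)\otimes\pi^\vee,A^\bullet)$. The only summand of $\End(W)$ with trivial infinitesimal character is the line of scalars.
\end{proof}

Note that $\Omega^k_\pi$ has trivial infinitesimal character, as does $\Omega^k_{\bP^d}$. It also has a central character, because the centres of $G$ and $B^\times$ act on $M$ in the same way up to inversion.

\begin{lemma}\label{lemfg}
The space $H^b_{\dR}(M)$ is the full dual of a finitely generated smooth representation $Q^b$ of $G$ over $C$. Likewise $H^b(\Omega^\bullet_\pi)$ is the full dual of a finitely generated smooth representation $Q^b_\pi$ over $E$.
\end{lemma}

\begin{proof}
By Poincar\'e duality for Stein spaces (\cite{GK1}) we can take $Q^b=H^{2d-b}_{\dR,c}(M)$. It is smooth, since $\fg$ acts trivially on it. Cover each height component of $M$ by the preimages of the closed chambers of the building, with their overconvergent structure. The non-empty finite intersections form finitely many $G$-orbits and have compact open stabilizers. Their de Rham cohomology is finite-dimensional (\cite{GK2}). So the dual of the \v Cech spectral sequence converges to the $Q^b$, and its terms are finite sums of compact inductions of finite-dimensional representations. Subquotients of finitely generated smooth representations are finitely generated, by Bernstein's theorem. The same argument applies to $Y$.
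\end{proof}

\noindent\textbf{The linear Weil action.} Let $S$ be a smooth partially proper rigid space over $C$. Its Hyodo--Kato cohomology is an algebra over the completion $\breve\Q_p$ of $\Q_p^{\mathrm{ur}}$, with a bijective Frobenius $\varphi$. There is a functorial and multiplicative isomorphism $H^\bullet_{\HK}(S)\widehat\otimes C\cong H^\bullet_{\dR}(S)$ (\cite[\S~4]{CN}). Suppose that $S$ has a Weil descent datum. If $w\in W_L$ induces the $i$-th power of the absolute Frobenius on the residue field, then $w\varphi^{-i}$ is $\breve\Q_p$-linear on $H_{\HK}^\bullet(S)$. Extending scalars gives a $C$-linear action of $W_L$ on $H^\bullet_{\dR}(S)$, functorial in $S$ and compatible with cup products. We call it the \emph{linear Weil action}.

For $S$ smooth and projective over $L$, the potentially semistable comparison theorem identifies it with the Weil action on the Weil--Deligne representation of $H^\bullet_{\et}(S,\Q_p)$. For $S=M$ it induces the action on
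\[
X_C=\Hom_{B^\times}\big(\rho,\Hom_G(Q^d,\pi)\big)
\]
used in \S~\ref{secMain}.

\medskip
\noindent\textbf{Uniformization.} Let $H'/\Q$ be the similitude group of $H$, with multiplier $\nu:H'\to\mathbb G_m$. Each place of $F_0$ above $p$ gives a splitting $H'(\Q_p)=\Q_p^\times\times H(F^+\otimes\Q_p)$ with $\Q_p^\times$ central. Write $H'(\A^\infty)=G\times H'(\A^{\infty,v})$. Choose a neat compact open subgroup $K'\subset H'(\A^{\infty,v})$ which contains this central $\Z_p^\times$, is hyperspecial at the primes used in $\bT$, and satisfies $K'\cap H(\A_{F^+}^{\infty,v})\subset K^v$. Put $\cY'=H'(\A^{\infty,v})/K'$. Extend $V$ and $W$ to $H'$, and put $\bV=W^\vee\otimes V$.

Let $\hS'$ and $T'$ be the analogues of $\hS$ and $T$ for $H'$, $K'$ and the same ideal $\fm\subset\bT$. Let $\Gamma_i$ be the stabilizers of representatives of the finite set $H'(\Q)\backslash\cY'$. Since $\Q_{>0}\cap\widehat\Z^\times=1$, the $\Gamma_i$ lie in $H(F^+)$, and $\hS$ is a direct summand of $\hS'$ as a $\bT[G]$-module. The $\Gamma_i$ are torsion-free discrete cocompact subgroups of $G$.

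Let $\cA$ be the space of locally constant $H'(\Q)$-equivariant maps $G\times\cY'\to\bV$. It is admissible and semisimple under $G$, and is the sum of its $\bT$-eigenspaces. Base change and local-global compatibility at $v$ give $\cA_\fm=\pi\otimes T'$. For a smooth representation $Q$, Shapiro's lemma gives
\begin{equation}\label{shapiro}
\bigoplus_iH^a(\Gamma_i,Q^\vee\otimes\bV)=\Ext^a_{G,\sm}(Q,\cA).
\end{equation}
If $Q$ is finitely generated, this space is finite-dimensional and only finitely many eigenspaces of $\cA$ contribute to it. Its $\fm$-primary part is then $\Ext^a_{G,\sm}(Q,\pi)\otimes T'$.

Consider the inner form of $H'$ which has signature $(1,n-1)$ at one real place, has $B^\times$ in place of $G$, and is unchanged elsewhere. It comes from a division algebra over $F$. Let $\Sh$ be its Shimura variety of level $K_BK'$, a smooth projective variety of dimension $d$ over $F$, and let $A\to\Sh$ be the universal abelian scheme. We use the following two known results. Replacing the hermitian space by its conjugate if necessary, and taking the matching splitting of $H'(\Q_p)$, we arrange that $G$ acts on $M$ as in (\ref{ladic}).

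\begin{enumerate}
\item[(U)] (\cite[Thm.~6.50, Cor.~6.51]{RZ}.) There is an isomorphism
\[
\Sh_C^{\an}\cong H'(\Q)\backslash(M\times\cY')=\coprod_i\Gamma_i\backslash M,
\]
equivariant for $B^\times$ and the Hecke operators. The descent datum of $\Sh$ is that of $M$, multiplied by an unramified homomorphism $z:W_L\to\Q_p^\times/\Z_p^\times$ acting on $\cY'$. On $M\times\cY'$, the reduction of $A$ has a framing, that is, a quasi-isogeny from a fixed $A_0/\overline{\mathbb F}_p$. The framing identifies the flat bundle attached to $\bV$ with $\bV\otimes\cO$. Its Hodge filtration is pulled back from $\bP^d$.

\item[(K)] (\cite[Thm.~1]{Kot}.) Let $\omega$ be a character of the finite adelic centre of $H'$. The $(\fm,\omega)$-part of $H^b_{\et}(\Sh,\bV)$ vanishes for $b\neq d$. For $b=d$, all its irreducible subquotients are isomorphic to $r_\fm\otimes\psi_\omega$. Here $\psi_\omega$ is a character attached to $\omega$ by class field theory; it is de Rham at $v$, with Weil representation $\omega\circ z$.
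\end{enumerate}

Kottwitz computes the Frobenius traces on the alternating sum, and shows that the degrees which occur have the same parity. As $r_\fm$ is irreducible, Chebotarev's theorem gives the subquotients. Purity then leaves a single degree, which is $d$ by the hard Lefschetz theorem. The signs in his formula ($r_\fm$ or its dual, $\omega$ or its inverse) depend only on conventions. Those above are the ones compatible with (U) and (\ref{ladic}).

We choose the extension of $\bV$ to $H'$ so that it is cut out, without Tate twist, from the relative cohomology of a power $A^s$ in degree $s$. It is cut out by an idempotent $\epsilon$, which is a linear combination of endomorphisms of $A^s$ over $\Sh$ and kills the other degrees (\cite[III.2]{HT}). Then $H^b(\Sh,\bV)=\epsilon H^{b+s}(A^s)$ in both \'etale and de Rham cohomology. Consequently
\begin{equation}\label{comp}
H^b_{\dR}(\Sh_C,\bV)=D_{\dR}\big(H^b_{\et}(\Sh,\bV)\big)_\sigma\otimes_EC,
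\end{equation}
compatibly with the filtrations and the linear Weil actions.

\begin{lemma}\label{lemunif}
Pull-back to $M\times\cY'$ gives an isomorphism
\[
H^b_{\dR}(\Sh_C,\bV)_\fm\xrightarrow{\ \sim\ }\Hom_G(Q^b,\pi)\otimes_ET' .
\]
It is equivariant for $B^\times$ and for $W_L$, which acts on $T'$ through $z$.
\end{lemma}

\begin{proof}
As $M$ is a disjoint union of Stein spaces, (U) gives $R\Gamma_{\dR}(\Sh_C,\bV)=\bigoplus_iR\Gamma(\Gamma_i,\Omega^\bullet(M)\otimes\bV)$. By (\ref{shapiro}) and Lemma \ref{lemfg}, the resulting spectral sequence has $\fm$-primary part $E_2^{a,b}=\Ext^a_{G,\sm}(Q^b,\pi)\otimes T'$. Let $G^0=\{g:|\det g|=1\}$, the stabilizer of the height zero component. Then $Q^b$ is compactly induced from $G^0$, and $\pi|_{G^0}$ is injective. So $E_2^{a,b}=0$ for $a>0$, and the edge map is bijective. It is clearly $B^\times$-equivariant.

Let $\mathbf A$ be the pull-back of $A$ to $\mathbf M=M\times\cY'$. The part of $H^1_{\dR}(\mathbf A)$ on which multiplication by $2$ acts as $2$ is stable under $W_L$. It is the space of horizontal sections of the relative $H^1_{\dR}$, and the framing embeds $H^1_{\mathrm{cris}}(A_0)\otimes C$ in it. We claim that the linear Weil action fixes these classes.

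This can be checked on the fibres at classical points. Such a fibre $\mathbf A_y$ has good reduction, so its Hyodo--Kato cohomology is the crystalline cohomology of the reduction. The reduction of $\mathbf A_{wy}$ is a Frobenius twist of that of $\mathbf A_y$. The map $w\varphi^{-i}$ from the cohomology of $\mathbf A_y$ to that of $\mathbf A_{wy}$ is inverse to pull-back by the relative Frobenius. By definition of the descent datum (\cite[3.48]{RZ}), the framing at $wy$ is the framing at $y$ followed by this relative Frobenius. The claim follows.

Taking products, we see that $W_L$ fixes $\bV\subset\epsilon H^s_{\dR}(\mathbf A^s)$. Hence the cup product
\[
H^b_{\dR}(\mathbf M)\otimes\bV\longrightarrow\epsilon H^{b+s}_{\dR}(\mathbf A^s),
\]
which is bijective by the Leray spectral sequence, is $W_L$-equivariant. So is pull-back along $\mathbf A^s\to A^s$. By (U), the group $W_L$ acts on $H^b_{\dR}(\mathbf M)$ through its action on $H^b_{\dR}(M)$ and through $z$ on $\cY'$. This proves the lemma.
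\end{proof}

\begin{proof}[Proof of Proposition \ref{propX}]
We first show that
\begin{equation}\label{mult}
\Hom_G(Q^b,\pi)=0\quad(b\neq d),\qquad\Hom_G(Q^d,\pi)\cong\rho\otimes\WD\otimes C .
\end{equation}
A character of the height, viewed as a locally constant function on $M$, is an eigenvector for $G\times B^\times\times W_L$. Its eigencharacter is the same in de Rham and in $\ell$-adic cohomology. So (\ref{mult}), like (\ref{ladic}), is unaffected by unramified twists, and we may assume that $\varpi$ acts trivially on $\pi$.

Choose global data with $F_v=L$ and $\bV$ trivial. For $K'$ small enough, a Poincar\'e series of a matrix coefficient of $\pi$ gives an $\fm$ with $T'\neq0$ (as in \cite{Har}). The vanishing for $b\neq d$ follows from Lemma \ref{lemunif} and (K).

The $\ell$-adic form of the spectral sequence in Lemma \ref{lemunif} (\cite{Har,Far}), together with (\ref{ladic}), shows that $H^d_{\et}(\Sh,\overline\Q_\ell)_\fm$ is a sum of $n\dim T'$ copies of $\rho$. Identify $\overline\Q_\ell$ and $C$ with $\mathbb C$ and compare with Betti cohomology. We find that the same holds for $H^d_{\dR}(\Sh_C)_\fm$. Thus $\Hom_G(Q^d,\pi)\cong\rho\otimes X_C$ with $\dim X_C=n$. By Lemma \ref{lemunif}, (\ref{comp}) and (K), every irreducible subquotient of $X_C$ is $\WD\otimes C$. This proves (\ref{mult}). The same argument applies at any level $K_B$.

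For $a\neq d$ we get $e_\pi H^a(\Omega^\bullet_\pi)=\Hom_G(Q^a_\pi,\pi)=0$. Since $H^b(\fg,H^a(\Omega_\pi^\bullet))=H^b(\fg)\otimes H^a(\Omega^\bullet_\pi)$, Lemma \ref{lemhom} gives the first assertion.

By (\ref{mult}), the $W_L$-equivariant maps $X_C\to D_\sigma\otimes C$ form a line in $\Hom_E(X,D_\sigma)\otimes C$. We may still assume that $\varpi$ acts trivially. Then $W_E\subset W_L$ acts semilinearly on both spaces, fixing $X$ and $D_\sigma$. On both, by construction, $\gamma\in W_E$ conjugates the linear action of $w$ into that of $\gamma w\gamma^{-1}$. The line is therefore stable under $W_E$, and by continuity under $\Gal_E$. It is defined over $E$ by the Ax--Sen--Tate theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmloc}]
By Lemma \ref{lemhom} (ii) we may assume that $W$ is trivial. Let $1\leq k\leq n$, and write $\fg=\fh\times\fh'$. Then
\[
H^\bullet(\fg,\Omega_\pi^{<k})=H^\bullet(\fh,\Omega_\pi^{<k})\otimes H^\bullet(\fh'),
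\]
and $H^\bullet(\fh')$ has Poincar\'e polynomial $P_n(t)^{[L:\Q_p]-1}$. The $E_2$-terms in Lemma \ref{keyL} are complete by Lemma \ref{lemfg}, so the later pages and the abutment are complete too. Apply the exact functor $e_\pi$. By (\ref{mult}) only the column $a=d$ survives, so
\[
e_\pi H^{d+b}(\fh,\Omega_\pi^{<k})=X\otimes\Sigma_k^b .
\]
By Lemmas \ref{lemhom} (i) and \ref{keyL} (i), the Poincar\'e polynomial of $\Ext^\bullet_{D(G)}(\pi^\vee,\Omega_\pi^{<k})$ is
\begin{equation}\label{poinc}
n\,t^d(1+t)(1+t^{2k-1})P_{n-1}(t)P_n(t)^{[L:\Q_p]-1}.
\end{equation}
Its lowest term comes from $\Ext^d_{D(G)}(\pi^\vee,\Omega_\pi^{<k})=X\otimes\Sigma_k^0$. As $\Sigma^0_n\to\Sigma_k^0$ is the identity of $E$, the projection $\Omega_\pi^\bullet=\Omega_\pi^{<n}\to\Omega_\pi^{<k}$ induces an isomorphism on $\Ext^d$.

Now take $k=n-j$. The kernel of $\Omega_\pi^{<k}\to Z_j[1-k]$ is a complex whose cohomology groups are the $H^a(\Omega_\pi^\bullet)$ with $a<k\leq d$. These are orthogonal to $\pi^\vee$ by Proposition \ref{propX}. Hence
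\[
\Ext^i_G(\pi_{c,j},\pi)=\Ext^{i+k-1}_{D(G)}(\pi^\vee,\Omega_\pi^{<k}).
\]
Since $j+k-1=d$, this proves (i), and (ii) follows from (\ref{poinc}).

In (iii), if $W'\not\cong W$ the infinitesimal characters differ. If $W'\cong W$, then $\pi'\not\cong\pi$, so $\rho$ is not the transfer of $\pi'$. Applying (\ref{mult}) to $\pi'$ gives $e_{\pi'}H^a(\Omega^\bullet_\pi)=0$ for all $a$, and the above computation with $\pi'$ in the first variable gives zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmglob}]
Put $k=n-j$. Let $\Phi_j'\subset X\otimes T'$ be the kernel of the map $x\otimes f\mapsto f_*c_j(x)$ with values in $\Ext^j_G(\pi_{c,j},\hS'^{\an})$. Define $\Phi_j\subset X\otimes T$ in the same way with $\hS$. We identify $\Phi_j'$ with a step of the Hodge filtration of $\Sh$, and then compare that filtration with the one of $r$.

\medskip\noindent(1) \emph{Reduction to group cohomology.} We have $(\hS'^{\an})^\vee=\bigoplus_iD(G)\otimes_{E[\Gamma_i]}V^\vee$. Each $\Gamma_i$ has a compact open fundamental domain in $G$, so $D(G)$ is free over $E[\Gamma_i]$. For any bounded complex $A^\bullet$ of $D(G)$-modules we therefore have
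\[
\cR(A^\bullet):=\RHom_{D(G)}\big((\hS'^{\an})^\vee,A^\bullet\big)=\bigoplus_iR\Gamma(\Gamma_i,A^\bullet\otimes V).
\]
By (\ref{shapiro}), the cohomology of $\cR(H^a(N^\bullet))$ is finite-dimensional, with $\fm$-primary part $\Ext^\bullet_{G,\sm}(Q^a_\pi,\pi)\otimes T'$. This vanishes for $a\neq d$, because $Q_\pi^a$ has a central character and $\Hom_G(Q^a_\pi,\pi)=0$. It follows that
\[
H^d\cR(N^\bullet)_\fm=X\otimes T',\qquad H^i\cR(Z_j)_\fm=H^{i+k-1}\cR(N^{<k})_\fm .
\]
By the definition of $c_j$, the space $\Phi'_j$ is the kernel of $H^d\cR(N^\bullet)_\fm\to H^d\cR(N^{<k})_\fm$.

\medskip\noindent(2) \emph{The Hodge filtration of $\Sh$.} The complex of sheaves $(W^\vee\otimes\Omega^\bullet_M)_\chi\otimes V$ descends to the dual BGG complex $\cN^\bullet$ of $\bV$ on $\Sh_C$. Recall the following from \cite{Fal,Sch}. The complex $\cN^\bullet$ is filtered quasi-isomorphic to the de Rham complex of $\bV$. Each $\cN^k$ is a vector bundle, pure of some Hodge degree $p_k$, and $p_0<\dots<p_d$. The Hodge spectral sequence degenerates. Hence
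\[
H^b(\Sh_C,\cN^{<k})=H^b_{\dR}(\Sh_C,\bV)/\Fil^{p_k}.
\]
By (K), the $\fm$-primary part of this group is zero for $b\neq d$.

The sections of $\cN^k$ on $M$ form a representation of $B^\times/K_B$ which is coinduced from a finite subgroup. It is therefore acyclic for $\Hom_{B^\times}(\rho,-)$. The $\Gamma_i$ have finite classifying spaces, so $\cR$ commutes with $\widehat\otimes_EC$ on complexes of Fr\'echet spaces. We obtain
\[
\cR(N^{<k})\widehat\otimes_E C\cong\RHom_{B^\times/K_B}\big(\rho,R\Gamma(\Sh_C,\cN^{<k})\big).
\]
In particular $\cR(N^{<k})$, and hence $\cR(Z_j)$, has finite-dimensional cohomology. Taking $\fm$-primary parts in degrees $d-1$ and $d$ gives
\begin{equation}\label{phi}
\Hom_G(\pi_{c,1},\hS'^{\an})_\fm=0,\qquad\Phi_j'\otimes C=\Hom_{B^\times}\big(\rho,\Fil^{p_k}H^d_{\dR}(\Sh_C,\bV)_\fm\big).
\end{equation}
The second equality holds inside $X_C\otimes T'$, through the isomorphism of Lemma \ref{lemunif}.

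\medskip\noindent(3) \emph{Comparison with $r$.} We claim that $T'_C$ has a complete flag for which
\begin{equation}\label{flag}
\gr(\Phi_j'\otimes C)=\Fil_j(r)\otimes\gr T'_C\qquad\text{for all }j .
\end{equation}
Enlarging $E$, decompose $T'=\bigoplus T'_\omega$ under the centre of $H'$. It suffices to treat one $\omega$. Consider the representation of $\Gal_L$
\[
\mathcal V=\Hom_{B^\times}\big(\rho,H^d_{\et}(\Sh,\bV)_{\fm,\omega}\big)\otimes\psi_\omega^{-1}.
\]
By (K), all its irreducible subquotients are isomorphic to $r$. By (\ref{comp}) and Lemma \ref{lemunif}, we have $D_{\dR}(\mathcal V)_\sigma\otimes C=X_C\otimes T'_\omega$, with $W_L$ acting on the first factor only.

Since $X_C$ is irreducible, a composition series of $\mathcal V$ corresponds to subspaces $X_C\otimes T_i$, for a complete flag $(T_i)$ of $T'_{\omega,C}$. The identification of $X_C\otimes T_i/T_{i-1}$ with $D_{\dR}(r)_\sigma\otimes C$ is $W_L$-equivariant. So it is a multiple of the isomorphism of Proposition \ref{propX}. The functor $D_{\dR}$ is exact for the filtrations, and the filtration of $r$ has $n$ jumps. Up to a common shift these must be $p_0,\dots,p_d$, and $\Fil^{p_k}$ induces $\Fil_j(r)$ on each graded piece. With (\ref{phi}) this proves (\ref{flag}).

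Since $\hS$ is a direct summand of $\hS'$, we have compatible decompositions $T'=T\oplus T''$ and $\Phi'_j=\Phi_j\oplus\Phi_j''$. For the flag induced on $T_C$, (\ref{flag}) gives $\gr(\Phi_j\otimes C)\subset\Fil_j(r)\otimes\gr T_C$, and similarly for $T''$. As $\dim\Phi_j'=j\dim T'$, both inclusions are equalities. So (\ref{flag}) holds for $\Phi_j$ and $T$.

\medskip\noindent(4) \emph{Proof of (ii).} Suppose that $x\otimes f\in\Phi_j$ with $f\neq0$. Looking at the first step of the flag which contains $f$, we get $x\in\Fil_j(r)$. Conversely, a generator $f$ of the smallest non-zero step satisfies $\Fil_j(r)\otimes f\subset\Phi_j\otimes C$. This condition on $f$ is linear and defined over $E$, so it has a non-zero solution in $T$.

Assume multiplicity one. Then $T_C$ is a sum of pairwise non-isomorphic simple modules $T_\beta$ over the Hecke algebra of $K^v$. That algebra acts on $\hS$ and commutes with $G$, so it preserves $\Phi_j$. Hence $\Phi_j\otimes C=\bigoplus X_\beta\otimes T_\beta$ for some subspaces $X_\beta\subset X_C$. We have just seen that $X_\beta\subset\Fil_j(r)\otimes C$. Counting dimensions gives $\Phi_j=\Fil_j(r)\otimes T$.

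\medskip\noindent(5) \emph{Proof of (i).} The module $(\hS^{\an})^\vee$ is finitely generated over the distribution algebra of $G_0=\GL_n(\cO_L)$. So $D(G)$-linear maps from it to $\cE_x^\vee$ are continuous. We obtain an exact sequence of finite-dimensional $\bT$-modules
\[
0\to\Hom_G(\pi_{c,1},\hS^{\an})\to\Hom_G(\cE_x,\hS^{\an})\to\Hom_G(\pi_{\alg},\hS^{\an})\to\Ext^1_G(\pi_{c,1},\hS^{\an}),
\]
whose last map is $f\mapsto\pm f_*c_1(x)$. By (\ref{phi}), restriction identifies $\Hom_G(\cE_x,\hS^{\an})_\fm$ with $\{f\in T\mid x\otimes f\in\Phi_1\}$. The latter space is killed by $\fm$, so the former equals $\Hom_G(\cE_x,\hS[\fm]^{\an})$. Now (i) follows from (ii).

\medskip\noindent(6) \emph{Proof of (iii).} The continuous dual $\hS^d$ of $\hS$ is finitely generated over the noetherian ring $\Lambda=\cO_E[[G_0]][1/p]$. Choose $t_1,\dots,t_h\in\fm$ with $\fm\hS^d=\sum t_i\hS^d$. Put $P=(\hS^{\an})^\vee$. By \cite[Thms.~5.2 and 7.1]{ST03}, the ring $D(G_0)$ is flat over $\Lambda$, we have $P=D(G_0)\otimes_\Lambda\hS^d$, and $P/\fm^aP=(\hS[\fm^a]^{\an})^\vee$.

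Consider the Koszul complexes of $(t_1^e,\dots,t_h^e)$ on $\hS^d$, for $e\geq1$. Their homology in positive degrees forms a pro-zero system. Indeed, the usual proof by induction on $h$ only uses that the kernels of the powers of an endomorphism of a noetherian module stabilize. By flatness the same holds for $P$. The ideals $(t_1^e,\dots,t_h^e)$ and $\fm^a$ define cofinal filtrations on $P$. Therefore
\[
\varinjlim_a\Ext^j_{D(G)}(P/\fm^aP,Z_j)
\]
is the $j$-th local cohomology of $\RHom_{D(G)}(P,Z_j)$ along $(t_1,\dots,t_h)$. This complex has finite-dimensional cohomology by step (2). So the limit is the direct summand of $\Ext^j_{D(G)}(P,Z_j)$ on which the $t_i$ are nilpotent, and in particular injects into that group. Thus every element of the finite-dimensional space $\Phi_j$ maps to zero in $\Ext^j_G(\pi_{c,j},\hS[\fm^a]^{\an})$ for $a$ large. Conversely, a class which vanishes there vanishes in $\Ext^j_G(\pi_{c,j},\hS^{\an})$.
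\end{proof}

\begin{remark}
Let $\cE_x\to\hS[\fm]^{\an}$ extend a non-zero $f\in T$. The closure of the image of the dual map surjects onto $\pi_{\alg}^\vee$. It meets $Z_1$ non-trivially, because $\cE_x$ is non-split. If $\pi_{c,1}$ is topologically irreducible, this closure is all of $\cE_x^\vee$, and the morphism is injective, as stated in Remark \ref{remshort}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cordual}]
The twist of $\tilde\pi\otimes W^\vee$ by $\theta$ is isomorphic to $\pi_{\alg}$. The Deligne--Fontaine module of $\tilde\pi$ is a Tate twist of $\DF^\vee$. Theorem \ref{thmloc} for $\tilde\pi\otimes W^\vee$ therefore gives
\[
\Ext^1_G(\pi_{c,1}^*,\pi_{\alg})\cong D_\sigma^\vee\cong\wedge^{n-1}D_\sigma,
\]
canonically up to a scalar. Now apply Theorem \ref{thmglob} at the conjugate place $\bar v$. The two identifications of $H(F_v^+)$ with $\GL_n(L)$ differ by $\theta$, up to an inner automorphism. The restriction of $r_\fm$ at $\bar v$ is a Tate twist of $r^\vee$. Its smallest Hodge step is the annihilator of $\Fil_{n-1}(r)$, which corresponds to the line $\wedge^{n-1}\Fil_{n-1}(r)$.
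\end{proof}

\end{document}
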